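# Optimal Binary Search Trees Need Quadratic Time under SETH

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given access frequencies for $n$ keys and for the $n+1$ gaps around them, Knuth's dynamic program from 1971 finds an optimal binary search tree in $O(n^2)$ time. Subquadratic algorithms are known when only the gaps have weight, when no frequency is too small, or when an approximation suffices. Whether the general problem can be solved in strongly subquadratic time has remained open.

We show that it cannot, unless the Strong Exponential Time Hypothesis (SETH) fails. Our main result reduces Max-$k$-SAT on $V$ variables to a single instance with $2^{V/2+o(V)}$ keys and polynomially bounded integer weights. The lower bound persists when the depth of every gap is given to within one as advice. The proof treats a search tree as a one-dimensional quadtree, fixes its coarse shape with heavy weights, and hides the formula in a perturbation.

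## 1 Introduction

Many textbook problems have a quadratic dynamic program that has resisted polynomial improvement for decades. For the Fréchet distance [5], edit distance [3], longest common subsequence and dynamic time warping [1, 6], we now have an explanation: an $O(n^{2-\varepsilon})$-time algorithm would refute SETH. We are not aware of such an explanation for one of the oldest examples, the optimal binary search tree.

Gilbert and Moore [10] gave a cubic dynamic program for the case where only the gaps between keys have weight. In 1971, Knuth [15] solved the general problem in $O(n^2)$ time, and Yao [24] later traced his speed-up to a quadrangle inequality. For gap weights alone, Hu and Tucker [12] and Garsia and Wachs [9] gave algorithms that run in $O(n\log n)$ time.

With key weights, subquadratic time has been reached only by relaxing the problem. Mehlhorn [20] showed that repeated bisection gives a tree whose expected search cost is within an additive constant of optimal. A search technique of Fredman [8] builds such a tree in linear time. Larmore [17] obtained additive error $o(1)$ in $O(n^{1.6})$ time. Karpinski, Larmore and Rytter [14] gave exact subquadratic algorithms for inputs in which no frequency is too small. This leaves the following question:

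> Can an optimal binary search tree be computed in $O(n^{2-\varepsilon})$ time for some $\varepsilon>0$?

**Search trees as quadtrees.** A related viewpoint appears in the work of van der Hoog, Rotenberg, Spalding-Jamieson and Wulf [11] on presorted point sets. They build a quadtree while describing each dyadic cell only by the ranks of its extreme points. This makes a long, lopsided descent through nested cells cheap. In one dimension, their recursion is essentially that of Fredman and Mehlhorn. For their lower bounds, they use inputs that agree on all the advice and differ only in small perturbations.

Our construction resembles their work in these two respects. A search tree is a one-dimensional quadtree whose points we may position freely, and Knuth's algorithm likewise knows a cell only by its two extreme ranks. We use this description to store information. We design a lopsided descent that passes only $N^{1+o(1)}$ keys but can end in any of $N$ cells, and we make both extreme ranks record which cell was chosen. The keys inside that cell then choose a second number. In this way $N^2$ trees tie for the optimum, and a perturbation of the weights makes each of them evaluate one truth assignment.

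We discuss further related work in Appendix A.

**Contribution and results.** We answer the question negatively under SETH. The lower bound is conditional, and it follows from this unconditional reduction.

**Theorem 1.** *Let $\Psi$ be a CNF formula with $V$ variables and $M\ge1$ clauses, each of width at most $k$. One can construct an integer $C$ and a search tree instance with*
$$2^{V/2}\le n\le 2^{V/2+O(V/\log V+k\log V)}$$
*keys and integer weights $O(Mn^7)$, such that the optimal cost equals $C$ plus the minimum number of clauses of $\Psi$ that an assignment falsifies. The construction takes $Mn\cdot\mathrm{polylog}(Mn)$ time.*

Hence Knuth's algorithm is optimal up to a factor $n^{o(1)}$ under SETH (Corollary 9). The same conclusion follows from the hardness of Max-3-SAT alone, or of satisfiability for circuits of linear size and logarithmic depth (Corollary 10). Table 1 summarises the picture.

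| Setting | Time | Reference |
|---|---|---|
| Gap weights only | $O(n\log n)$ | [9, 12] |
| Additive error $O(1)$ | $O(n)$ | [8, 20] |
| Additive error $o(1)$ | $O(n^{1.6})$ | [17] |
| No frequency too small | subquadratic | [14] |
| General | $O(n^2)$ | [15] |
| General, integer weights at most $n^8$ | no $O(n^{2-\varepsilon})$ under SETH | Corollary 9 |
| The same, with gap depths known to within one | no $O(n^{2-\varepsilon})$ under SETH | Corollary 11 |

*Table 1: The complexity of optimal binary search trees. Errors refer to weights that sum to one. The last two rows are new.*

## 2 Preliminaries

All logarithms are to base two. For a positive integer $x$, let $\nu(x)$ be the exponent of the largest power of two that divides $x$.

**Search trees.** The input consists of non-negative *key weights* $p_1,\dots,p_n$ and *gap weights* $q_0,\dots,q_n$. A *search tree* $T$ is an ordered tree with $n$ internal nodes, each with two children. From left to right, the internal nodes are the keys $1,\dots,n$ and the leaves are the gaps $0,\dots,n$. The root has depth zero, and
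$$\mathrm{cost}(T)=\sum_{i=1}^n p_i\,(\mathrm{depth}(\text{key }i)+1)+\sum_{i=0}^n q_i\,\mathrm{depth}(\text{gap }i).$$
The task is to compute the minimum cost. An optimal tree yields this number in linear time.

**Model and hypotheses.** We work on the Word RAM with $\Theta(\log n)$-bit words. SETH [13] states that for every $\delta>0$ there is a $k$ such that $k$-SAT on $V$ variables has no $O(2^{(1-\delta)V})$-time algorithm. The Max-3-SAT hypothesis (see [19]) states that Max-3-SAT has no such algorithm for any $\delta>0$. Our reduction is deterministic, so the randomised versions of these hypotheses give lower bounds for randomised algorithms.

**Dyadic tilings.** A *cell of size $\sigma$* is an interval $[a2^\sigma,(a+1)2^\sigma)$ with $a,\sigma\in\mathbb Z$. Fix an integer $H$. Give the root of a search tree the cell $[0,2^H)$, and give the children of each node the two halves of its cell. A node of depth $\delta$ then has a cell of size $H-\delta$, and the cells of the gaps tile $[0,2^H)$ from left to right.

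Conversely, every partition of $[0,2^H)$ into $n+1$ cells comes from exactly one search tree. Indeed, if there is more than one part, then the midpoint is a boundary, and we recurse on both halves.

Let $x_i$ be the boundary between gaps $i-1$ and $i$. It is the midpoint of the cell of key $i$. If $x_i$ is an integer, then
$$\mathrm{depth}(\text{key }i)+1=H-\nu(x_i). \tag{1}$$

**Elastic instances.** An *elastic instance* consists of an integer $H$, non-negative integer key weights $p_1,\dots,p_n$, and a sequence of *tiles* $0,\dots,n$. Tile $i$ has a size $\sigma_i\in\{0,\dots,H-1\}$ and is either *rigid* or *elastic*. An elastic tile has an integer *price* $e_i$ of either sign. For a rigid tile we set $e_i=0$.

A *legal tiling* partitions $[0,2^H)$ into $n+1$ cells, one for each tile, in order. The cell of tile $i$ has size $\sigma_i$, except that an elastic tile may be *stretched* to size $\sigma_i+1$. The *value* of a legal tiling is
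$$\sum_{i\text{ stretched}}e_i-\sum_{i=1}^n p_i\,\nu(x_i).$$
The *mass* of the instance is $E=1+\sum_i|e_i|+\sum_i p_i$.

## 3 Satisfiability via Arithmetic Progressions

We first turn a formula into a problem about table entries along an arithmetic progression.

A *progression instance* has positive integer parameters $b$, $D$ and $K$, the number $N=2^{bD}$, and a power of two $Q\ge2^b$. It consists of tables $f_1,\dots,f_Q$ that map $\{0,\dots,3QN-1\}$ to the non-negative integers, with $\sum_j\max f_j<K$. Its *optimum* is the minimum of
$$\Phi(m,d)=\sum_{j=1}^Q f_j(Qm+jd)$$
over all integers $0\le m<N$ and $0\le d\le 2N$.

The next lemma stores truth values in residues modulo primes, an idea that goes back to Stockmeyer and Meyer [21].

**Lemma 2.** *Let $\Psi$ be as in Theorem 1, with $V$ sufficiently large. Set*
$$b=2\lceil\log V\rceil,\qquad D=\Big\lceil \tfrac{V}{2(b-1)}\Big\rceil,\qquad Q=2^{kb},\qquad K=M+1.$$
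*There is a progression instance with these parameters whose optimum is the minimum number of falsified clauses. It can be built with $(Q+M)QN\cdot V^{O(1)}$ arithmetic operations.*

*Proof.* The interval $(2^{b-1},2^b)$ contains $\Omega(V^2/\log V)$ primes. Choose $2D$ of them, $P_1,\dots,P_{2D}$. Split the variables into $2D$ blocks of at most $b-1$ variables each. A residue modulo $P_i$ encodes an assignment to block $i$ by its lowest bits. Every assignment to the block occurs, since $P_i>2^{b-1}$.

A pair $(m,d)$ encodes a full assignment: block $i$ reads $m\bmod P_i$ if $i\le D$, and $(m+d)\bmod P_i$ otherwise. Any $D$ of the primes have product less than $N$. By the Chinese remainder theorem, every full assignment is therefore encoded by some $m\in[0,N)$ and $m+d\in[N,2N)$. For this pair, $0<d<2N$.

Now fix a clause. Let $A$ be the product of the primes $P_i$ with $i\le D$ whose blocks meet the clause. Let $A'$ be the corresponding product for $i>D$. Then $A$ and $A'$ are odd and coprime, and $AA'\le Q$. Assign the clause to the index $j\in[1,AA']$ with $j\equiv0\pmod A$ and $j\equiv Q\pmod{A'}$. The number $y=Qm+jd$ satisfies
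$$y\equiv Qm\pmod A,\qquad y\equiv Q(m+d)\pmod{A'}.$$
As $Q$ is invertible modulo $A$ and $A'$, the number $y$ alone determines every variable of the clause.

Let $f_j(y)$ count the clauses assigned to $j$ that are falsified by the values decoded from $y$. Then $\Phi(m,d)$ counts the clauses falsified by the assignment that $(m,d)$ encodes, and $\sum_j\max f_j\le M$. Each clause contributes to a single table of length $3QN$, which gives the running time. ∎

## 4 A Reduction from Progressions to Search Trees

Our reduction produces an elastic instance. Gap weights can enforce legality, as we show in Section 5:

**Theorem 3.** *Consider an elastic instance of mass $E$ that has a legal tiling. With $O(n+H)$ arithmetic operations we can compute an integer $C_0$ and integer gap weights $q_i\in[8nE,\,12nE\cdot2^H]$ such that, for the weights $(p,q)$:*

- *every optimal search tree corresponds to a legal tiling, and*
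- *the tree of any legal tiling costs $C_0$ plus the value of that tiling.*

For the rest of this section, fix a progression instance. Define
$$G=2^{2D+5}QN,\qquad s_i=\log(2Q)+ib,\qquad t_i=\log(32QN)+i(b+2)\qquad(0\le i<D),$$
and let $S=t_{D-1}$. Note that $0<s_0<\dots<s_{D-1}<t_0<\dots<t_{D-1}$.

**Slots and offsets.** We group the tiles into *slots*. All tiles in a slot have the same size $s$, and the *nominal length* of the slot is $G2^s$. From left to right, there are:

- the *left part*, with $Q$ slots of each size $S,S-1,\dots,1$;
- the *middle part*, with $4Q$ slots of size $0$;
- the *right part*, with $Q$ slots of each size $1,2,\dots,S$.

The nominal lengths sum to $QG2^{S+2}$, and we define $2^H$ to be this number. The *nominal position* of a boundary between slots is the total nominal length to its left. Both ends of a slot of size $s$ have nominal positions divisible by $G2^s$. This holds because all slots before it, or all slots after it, have size at least $s$.

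In a legal tiling, the *offset* of a boundary is its actual position minus its nominal position. The offset is zero at $0$ and at $2^H$.

### 4.1 Springs and Rulers

An *idle* slot has $G$ rigid tiles. We use two other kinds of slot: a spring changes the offset at a convex cost, and a ruler charges an arbitrary function of the offset. All keys have weight zero unless a ruler gives them a weight.

**Springs.** Let $\alpha\le0\le\beta$ be integers with $\beta-2\alpha\le G$. Let $\varphi$ be a convex integer function on $\{\alpha,\dots,\beta\}$. A *spring* with range $[\alpha,\beta]$ and cost $\varphi$ has $G+\alpha$ tiles. The first $\beta-\alpha$ of them are elastic, and the $\ell$th has price $\varphi(\alpha+\ell)-\varphi(\alpha+\ell-1)$. A *mirrored* spring has the same tiles in reverse order. If exactly $r-\alpha$ tiles are stretched, we call $r\in[\alpha,\beta]$ the *extension* of the spring.

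**Lemma 4.** *A spring of size $s$ with extension $r$ increases the offset by $r2^s$, and contributes at least $\varphi(r)-\varphi(\alpha)$ to the value. If it starts at a multiple of $2^{s+1}$, then for every $r$ in its range its tiles can be laid out as cells so that equality holds. The same is true of a mirrored spring that ends at a multiple of $2^{s+1}$.*

*Proof.* The length of the spring is $(G+\alpha+r-\alpha)2^s=(G+r)2^s$. By convexity the prices are non-decreasing, so it is cheapest to stretch the first $r-\alpha$ tiles. Their prices sum to $\varphi(r)-\varphi(\alpha)$. If the spring starts at a multiple of $2^{s+1}$, these stretched tiles are cells, and so are the tiles after them. The mirrored case is symmetric. ∎

**Rulers.** Let $R=2^h$ with $4R\le G$, and let $g:\{0,\dots,R-1\}\to\mathbb Z$. A *ruler* with width $h$ and table $g$ has $G$ rigid tiles. For $1\le\ell\le R$:

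- the key after its $\ell$th tile has weight $g(R-\ell)-\min g$;
- the key after its $(R+\ell)$th tile has weight $\max g-g(R-\ell)$.

A ruler of size $s$ *reads* $z$ if its offset is congruent to $z2^s$ modulo $2^{s+h+2}$ and $0\le z<R$. In other words, bits $s,\dots,s+h-1$ of the offset spell $z$, and the next two bits are zero.

**Lemma 5.** *A ruler of size $s$ that reads $z$ contributes $g(z)+\kappa$ to the value, where $\kappa$ depends only on $s$, $h$ and $g$.*

*Proof.* Let $1\le\ell\le2R$. The key after the $\ell$th tile lies at a position congruent to $(z+\ell)2^s$ modulo $4R\cdot2^s$. Since $0<z+\ell<4R$, this position has valuation $s+\nu(z+\ell)$.

For $1\le\ell\le R$, pair the keys after tiles $\ell$ and $R+\ell$. Their weights sum to $W=\max g-\min g$. We have $0<z+\ell<2R$, so their valuations are equal unless $z+\ell=R$. In that one case the second valuation is larger by one, and the second key has weight $\max g-g(z)$. The contribution of the ruler is therefore
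$$-W\sum_{\ell=1}^{R}\big(s+\nu(z+\ell)\big)-\big(\max g-g(z)\big).$$
Among $z+1,\dots,z+R$, exactly $R/2^a$ numbers are divisible by $2^a$ for each $1\le a\le h$, and none is divisible by $2R$. Thus $\sum_\ell\nu(z+\ell)=R-1$, whatever the value of $z$. ∎

### 4.2 The Construction

The left part chooses a number $m$ and writes it into the offset twice, once in the high bits and once in the low bits. The high bits select the cell that contains the middle part, so the right part must agree with them. The right part writes $N-1-m$ into its own low bits. The middle part connects these two offsets by a chain of springs, which traces an arithmetic progression.

Let
$$Z=2Q(N-1),\qquad \Gamma=80KQ^2N^2,\qquad h_i=t_i+b-s_i=\log(16N)+b+2i.$$
Then $2^{h_i+2}\le G$, because $2^b\le Q$. For a number with $h_i$ bits, call its highest $b$ bits its *head* and its lowest $b$ bits its *tail*. Every slot not mentioned below is idle.

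**The left part.** For each $0\le i<D$:

- One slot of size $t_i$ is a spring with range $[0,2^b-1]$ and cost zero. Denote its extension by $c_i$.
- The first slot of size $s_i$ is a spring with the same range and cost. Denote its extension by $m_i$.
- The next slot is a ruler of width $h_i$. Its table is $0$ where the tail equals the head, and $\Gamma$ elsewhere.

**The right part.** For each $0\le i<D$:

- The first slot of size $s_i$ is a ruler of width $h_i$. Its table is $0$ where the tail and the head sum to $2^b-1$, and $\Gamma$ elsewhere.
- The next slot is a mirrored spring with range $[-(2^b-1),0]$ and cost zero. Denote its extension by $-m'_i$.
- One slot of size $t_i$ is a mirrored spring with the same range and cost. Denote its extension by $-c'_i$.

**The middle part.** Let $\hat f_j(z)=f_j(z/2)$ if $z$ is even and $z<6QN$, and let $\hat f_j(z)=K$ otherwise. All rulers in the middle part have width $\log(8QN)$. The first $2Q+2$ slots are, in order:

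- A ruler with table $g_0(z)=-K\big(z^2+(Z-z)^2\big)$.
- For $j=1,\dots,Q$, a spring with range $[0,4N]$ and cost $KQr^2$, followed by a ruler with table $g_j$. Denote the extension of the spring by $r_j$. The tables are $g_j=\hat f_j$ for $j<Q$, and $g_Q(z)=\hat f_Q(z)-2Kz(z-Z)$.
- A spring with range $[-6QN,2QN]$ and cost $Kr^2$. Denote its extension by $r_*$.

All of these springs satisfy $\beta-2\alpha\le G$, and all of these rulers satisfy $4R\le G$.

### 4.3 The Value of a Legal Tiling

Given the extensions, define
$$m=\sum_i m_i2^{ib},\qquad m'=\sum_i m'_i2^{ib},\qquad z_0=2Qm,\qquad z'=2Qm',\qquad z_j=z_0+r_1+\dots+r_j.$$
Then $0\le z_0,z'\le Z<2QN$, and $0\le z_j<6QN$ for all $j$. Let $F$ be the number of violated equations among
$$m_i=c_i\quad\text{and}\quad m'_i+c'_i=2^b-1\qquad(0\le i<D).$$
Finally, let
$$B=Q\sum_{j=1}^Q r_j^2+r_*^2-z_0^2-(Z-z_0)^2-2z_Q(z_Q-Z).$$

**Lemma 6.** *There is an integer $C_1$, determined by the instance, with the following property. Every legal tiling satisfies $c_i=c'_i$ for all $i$, satisfies $r_*=z'-z_Q$, and has value at least*
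$$C_1+\Gamma F+KB+\sum_{j=1}^Q\hat f_j(z_j). \tag{2}$$
*Equality holds if every spring attains the bound of Lemma 4.*

*Proof.* Write $X=\sum_i c_i2^{t_i}$ and $X'=\sum_i c'_i2^{t_i}$. Counting from position $0$, the left ruler of size $s_i$ has offset
$$X+\sum_{i'\ge i}m_{i'}2^{s_{i'}}.$$
The second term is less than $2QN<2^{t_0}$, so the summands occupy disjoint bits. The digit $c_i$ occupies bits $t_i,\dots,t_i+b-1$, and the next two bits are zero. Since $t_i+b=s_i+h_i$, the ruler reads a number with head $c_i$ and tail $m_i$.

Counting backwards from position $2^H$, the right ruler of size $s_i$ has offset $X'+\sum_{i'\ge i}m'_{i'}2^{s_{i'}}$. It reads a number with head $c'_i$ and tail $m'_i$. By Lemma 5, these $2D$ rulers together contribute $\Gamma F$ plus a constant.

The middle ruler with table $g_j$ has offset $X+z_j$. Here $X$ is divisible by $2^{t_0}=32QN$ and $0\le z_j<8QN$, so this ruler reads $z_j$.

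Computing the offset at the end of the middle part from both sides gives
$$X+z_Q+r_*=X'+z'.$$
We have $|z_Q+r_*-z'|<8QN$, while $X-X'$ is divisible by $32QN$. Hence $X=X'$, so $c_i=c'_i$ for all $i$, and $r_*=z'-z_Q$.

Summing Lemmas 4 and 5 over all slots gives (2), where $C_1$ collects the constants $\kappa$ and $-\varphi(\alpha)$. ∎

The purpose of the right part is the identity in the next proof. On their own, the $Q$ equal springs would prefer one common difference over all others. The last spring cancels this preference exactly, for every $m$ at once.

**Lemma 7.** *Every legal tiling has value at least $C_1+\min\Phi$.*

*Proof.* We have $\min\Phi<K$ and $\hat f_j\ge0$. First suppose that $F\ge1$. Then
$$B\ge-z_0^2-(Z-z_0)^2-2z_Q^2\ge-Z^2-72Q^2N^2\ge-76Q^2N^2,$$
so (2) is at least $C_1+K$.

Now suppose that $F=0$. Since $c_i=c'_i$, we get $m_i+m'_i=2^b-1$ for all $i$. Hence $m'=N-1-m$ and $z'=Z-z_0$. Substituting $r_*=Z-z_0-z_Q$ into $B$ yields
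$$B=Q\sum_j r_j^2-(z_Q-z_0)^2=\sum_{j<j'}(r_j-r_{j'})^2. \tag{3}$$
If the $r_j$ are not all equal, then $B\ge1$, and (2) is at least $C_1+K$. If they all equal an odd number, then $z_1$ is odd and $\hat f_1(z_1)=K$, with the same conclusion.

Otherwise $r_j=2d$ for all $j$, for some $0\le d\le2N$. Then $z_j=2(Qm+jd)$, and (2) equals $C_1+\Phi(m,d)$. ∎

**Lemma 8.** *For all $0\le m<N$ and $0\le d\le2N$, there is a legal tiling of value $C_1+\Phi(m,d)$.*

*Proof.* Let $m_0,\dots,m_{D-1}$ be the digits of $m$ in base $2^b$. Choose the extensions
$$c_i=c'_i=m_i,\qquad m'_i=2^b-1-m_i,\qquad r_j=2d,\qquad r_*=z'-z_Q.$$
All of them lie in their ranges. The resulting changes of the offset sum to zero, so the slots have total length $2^H$.

It remains to check alignment.

- In the left part, a slot of size $s$ is preceded only by springs of size at least $s$, so it starts at a multiple of $2^s$. A spring of size $s$ is preceded only by springs of larger size, so it starts at a multiple of $2^{s+1}$.
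- The right part is symmetric, counting backwards from $2^H$. In particular, a mirrored spring of size $s$ ends at a multiple of $2^{s+1}$.
- In the middle part all positions are integers. Every spring starts at an even position, because $X$ and all the $z_j$ are even.

Thus the tiles of the rulers and idle slots are cells, and Lemma 4 lays out every spring with equality. We have $F=0$, and $B=0$ by (3). By Lemma 6, the value is $C_1+\Phi(m,d)$. ∎

*Proof of Theorem 1.* We may assume that $V$ is large, by adding unused variables. Apply Lemma 2 and build the elastic instance above. By Lemmas 7 and 8, it has a legal tiling, and its minimum value is $C_1$ plus the minimum number of falsified clauses. Theorem 3 now gives the search tree instance, with $C=C_0+C_1$.

There are $(2S+4)Q$ slots, each with between $G/2$ and $G$ tiles. Hence $QG\le n=O(SQG)$. We have
$$V/2\le\log N\le V/2+O(V/\log V),\qquad D=O(V/\log V),\qquad \log Q=O(k\log V),$$
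and $S=O(\log(QN))$. This gives the stated bounds on $n$.

Every price and key weight is $O(KQ^2N^2)=O(Mn^2)$ in absolute value, so $E=O(Mn^3)$. Moreover $2^S\le GN\le n^2$, so $2^H\le4n^3$. By Theorem 3, all weights are $O(Mn^7)$.

Given the tables $f_j$, the prices, the weights and the constant $C$ take $O(n)$ arithmetic operations on numbers of $O(\log(Mn))$ bits. Together with Lemma 2, this gives the running time. ∎

## 5 Elastic Tilings via Gap Weights

We now prove Theorem 3. The lengths of the gap cells sum to $2^H$ in every search tree. We may therefore add their sum to the objective, and this decouples the depths of the gaps. This is the usual Lagrangian treatment of Kraft's equality; compare the coin collector's problem of Larmore and Hirschberg [18].

*Proof of Theorem 3.* Let $a_i=2^{\sigma_i}$ if tile $i$ is elastic, and $a_i=\frac34 2^{\sigma_i}$ if it is rigid. Set
$$\Lambda=12nE,\qquad q_i=\Lambda a_i-e_i.$$
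These weights are integers. They lie in the stated range, because $\frac34\le a_i\le2^{H-1}$ and $|e_i|\le E$.

Consider any search tree $T$, and let $\tau_i=H-\mathrm{depth}(\text{gap }i)$ be the size of the cell of gap $i$. This number may be negative. Define $\pi_i(\tau)=2^\tau-a_i\tau$ for $\tau\in\mathbb Z$. Since $\sum_i2^{\tau_i}=2^H$, we have
$$\mathrm{cost}(T)=\Lambda\Big(H\sum_i a_i-2^H+\sum_i\pi_i(\tau_i)\Big)+\rho(T), \tag{4}$$
where
$$\rho(T)=\sum_i p_i\,(\mathrm{depth}(\text{key }i)+1)-\sum_i e_i\,\mathrm{depth}(\text{gap }i).$$
Keys have depth less than $n$ and gaps have depth at most $n$, so $|\rho(T)|\le nE$.

The increments $\pi_i(\tau+1)-\pi_i(\tau)=2^\tau-a_i$ are strictly increasing in $\tau$.

- For a rigid tile, the increments at $\tau=\sigma_i-1$ and $\tau=\sigma_i$ are $-2^{\sigma_i}/4$ and $2^{\sigma_i}/4$.
- For an elastic tile, the increments at $\tau=\sigma_i-1$, $\sigma_i$ and $\sigma_i+1$ are $-2^{\sigma_i}/2$, $0$ and $2^{\sigma_i}$.

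Hence $\pi_i$ is minimised exactly at the sizes allowed for tile $i$, and every other size exceeds the minimum by at least $1/4$.

It follows that the first term of (4) is the same for all legal tilings. For every other tree it is larger by at least $\Lambda/4=3nE$, whereas $\rho$ varies by at most $2nE$. Since a legal tiling exists, every optimal tree is legal.

In a legal tiling, every $x_i$ is an integer. Gap $i$ has depth $H-\sigma_i-1$ if its tile is stretched, and depth $H-\sigma_i$ otherwise. By (1), $\rho(T)$ equals the value of the tiling plus
$$H\sum_i p_i-\sum_i e_i(H-\sigma_i).$$
Adding this constant to the first term of (4) gives $C_0$. ∎

## 6 Consequences of the Reduction

### 6.1 Optimality of Knuth's Algorithm

**Corollary 9.** *Let $0<\varepsilon\le1$. Suppose that optimal binary search trees with integer weights at most $n^8$ can be computed in $O(n^{2-\varepsilon})$ time. Then Max-SAT on formulas with $2^{o(V)}$ clauses of width $o(V/\log V)$ can be solved in $2^{(1-\varepsilon/2)V+o(V)}$ time. In particular, both SETH and the Max-3-SAT hypothesis fail.*

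*Proof.* Theorem 1 produces, in $2^{V/2+o(V)}$ time, an instance with $n=2^{V/2+o(V)}$ keys. Its weights are $O(Mn^7)$, which is at most $n^8$ for large $V$. Solving it takes $2^{(1-\varepsilon/2)V+o(V)}$ time. For constant $k$ there are only polynomially many distinct clauses of width $k$, and the saving $\varepsilon/2$ does not depend on $k$. ∎

### 6.2 Circuit Satisfiability

Since the reduction tolerates wide clauses, it also applies to a class of circuits that is more expressive than sparse $k$-CNF formulas.

**Corollary 10.** *Under the assumption of Corollary 9, satisfiability of fan-in-two circuits with $V$ inputs, size $O(V)$ and depth $O(\log V)$ can be decided in $2^{(1-\varepsilon/2)V+o(V)}$ time.*

*Proof.* We use Valiant's depth reduction [22] (see also [23]). In such a circuit, one can efficiently find $O(V/\log\log V)$ wires whose removal leaves every gate dependent on at most $\sqrt V$ inputs and removed wires.

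Enumerate the $2^{o(V)}$ possible values of the removed wires. For each choice, the requirement that these values are correct and that the output is true is a CNF formula in the inputs. It has width at most $\sqrt V$ and $O(V2^{\sqrt V})$ clauses. Apply Corollary 9 to each of these formulas. ∎

### 6.3 Hardness with Advice

The lower bounds in [11] hold although the sorted order of the input is given. Ours survives advice about the output itself. It also shows that very light keys already destroy the tractability of the Hu–Tucker case.

**Corollary 11.** *Corollaries 9 and 10 remain true if the algorithm is only required to handle inputs with both of these properties:*

1. *For every gap, the input lists two consecutive integers, one of which is the depth of that gap in each optimal tree.*
2. *The total weight of all keys is less than $1/n$ times the weight of the lightest gap.*

*Proof.* By Theorem 3, gap $i$ has depth $H-\sigma_i-1$ or $H-\sigma_i$ in every optimal tree, and the reduction knows these numbers. Moreover, $\sum_i p_i<E$ and $q_i\ge8nE$ for all $i$. ∎

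## 7 Conclusion and Open Problems

Under SETH, the exponent in Knuth's running time cannot be improved. Three questions remain.

First, our instances use both key weights and gap weights. With gap weights alone, the problem is solvable in $O(n\log n)$ time. Our proof does not cover the opposite case, in which only keys have weight, because Theorem 3 relies on the gap weights.

Second, our bound leaves room for savings of $n^{o(1)}$. We do not know whether the general problem can be solved in $O(n^2/\log n)$ time.

Third, the problem is subquadratic when no frequency is too small [14], and hard for integer weights up to $n^8$. We did not optimise this exponent. It would be interesting to know the smallest ratio between weights at which quadratic time becomes necessary.

## A Further related work

Künnemann, Paturi and Schneider [16] relate several one-dimensional dynamic programs to core problems of fine-grained complexity. In that setting, a quadrangle inequality leads to near-linear algorithms. Our result shows that for the interval recurrence of Knuth and Yao, a quadrangle inequality does not lead below quadratic time, unless SETH fails.

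Abboud, Hansen, Vassilevska Williams and Williams [2] based the hardness of sequence problems on satisfiability for models stronger than CNF formulas. Corollary 10 is in the same spirit. Forcing numbers to be equal through strict convexity, as in identity (3), is familiar from Behrend's construction [4].

Finally, strongly subquadratic algorithms have recently been found for 3SUM; see Chan, Itakura, Ma and Yu [7]. Our reduction starts from satisfiability and makes no assumption about 3SUM.
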